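\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\bn}{\mathbf n}\newcommand{\by}{\mathbf y}
\newcommand{\bx}{\mathbf x}\newcommand{\bz}{\mathbf z}
\newcommand{\bk}{\mathbf k}\newcommand{\bN}{\mathbf N}
\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cI}{\mathcal I}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}\newcommand{\su}{\mathsf u}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{An asymptotic formula for the sixth moment of $L$-series of holomorphic cusp forms on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}
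\maketitle

\begin{abstract}
We prove an asymptotic formula with a power-saving error term for the sixth moment of $L_f(1/2+it)$, where $f$ runs over the Hecke cusp forms of level one and weight $2k\asymp K$, and $|t|\ll K$. The main term is the full conjectured polynomial of degree nine.
\end{abstract}

\section{Introduction}

Our notation is that of \cite{IK}, with $e(x)=\exp(2\pi ix)$. Let $H_{2k}$ be the basis of normalized Hecke eigenforms in the space of cusp forms of weight $2k$ for $SL_2(\Z)$. For $f\in H_{2k}$ write
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{k-1/2}e(nz),\quad
L_f(s)=\sum_{n\ge1}\frac{\lambda_f(n)}{n^s},\quad
\omega_f=\frac{\Gamma(2k-1)}{(4\pi)^{2k-1}\ip{f,f}}.
\]
Put $Q=|k+it|/2\pi$. For $\bz\in\mathbb C^6$ and a three-element set $I\subset\{1,\dots,6\}$ put
\[
s_I=\sum_{i\in I}z_i-\sum_{j\notin I}z_j,\qquad
\mathcal Z_I(\bz)=\frac{1}{\zeta(3+s_I)}\prod_{i\in I,\ j\notin I}\zeta(1+z_i-z_j).
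\]
The sum $\sum_IQ^{s_I}\mathcal Z_I(\bz)$ is symmetric in $\bz$, so its poles along $z_i=z_j$ cancel. Its value at $\bz=0$ is $P(\log Q^2)$, where $P$ is a polynomial of degree $9$ with leading coefficient $42/(9!\,\zeta(3))$; see \cite{CFKRS}. For $W\in C_c^\infty((0,\infty)\times\R)$ define
\begin{multline*}
\cM(\bz)=\sum_k\int W\Big(\frac kK,\frac tK\Big)\sum_{f\in H_{2k}}\omega_f
\prod_{j=1}^3Q^{z_j}L_f(\tfrac12+it+z_j)\\
\times\prod_{j=4}^6Q^{-z_j}L_f(\tfrac12-it-z_j)\,dt,
\end{multline*}
\[
\cP_I(\bz)=\mathcal Z_I(\bz)\sum_k\int W\Big(\frac kK,\frac tK\Big)Q^{s_I}\,dt .
\]
We prove the following two theorems.

\begin{Th}\label{T1}
There is an absolute constant $\delta>0$ such that, for $K\ge2$ and $\max|z_j|\le\delta$,
\[
\cM(\bz)=\sum_I\cP_I(\bz)+O_W(K^{2-\delta}).
\]
\end{Th}

\begin{Th}\label{T2}
There is an absolute constant $\delta>0$ such that, for $K\ge2$ and all intervals $J_1\subset[K,2K]$, $J_2\subset[-K,K]$,
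\[
\sum_{k\in J_1}\sum_{f\in H_{2k}}\omega_f\int_{J_2}|L_f(\tfrac12+it)|^6dt
=\sum_{k\in J_1}\int_{J_2}P\Big(\log\frac{k^2+t^2}{4\pi^2}\Big)dt+O(K^{2-\delta}).
\]
\end{Th}

In particular,
\begin{equation}\label{lead}
\sum_{K<k\le2K}\sum_{f\in H_{2k}}\omega_f\int_0^K|L_f(\tfrac12+it)|^6dt\sim\frac{42}{9!\,\zeta(3)}K^2(\log K^2)^9 .
\end{equation}
The main terms are those predicted by the recipe of \cite{CFKRS}, and $42$ is the constant of Conrey and Ghosh \cite{CG}. We do not compute $\delta$.

Bykovskii and Frolenkov \cite{BF} evaluated the second moment on the critical line, uniformly in the weight, the level and $t$. At the central point, see \cite{Iv} for the fourth moment in the spectral aspect and \cite{Kh} for an upper bound for the fifth. The result closest to ours is due to Young \cite{Y}. He bounded the second moment of $L(1/2+it,\phi\times u_j)$, for a fixed $GL(3)$ form $\phi$, to within $K^\varepsilon$ of the expected size, and noted that his method applies to holomorphic forms. We have not found even the leading term \eqref{lead} in the literature.

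Our family has about $K^3$ members $(f,t)$, and $|L_f|^6$ has conductor $K^{12}$. This fourth-power relation is the convexity barrier. Young pointed out that any shortening of the family gives subconvexity, and Theorem \ref{T2} is an asymptotic formula already for intervals of length $K^{1-\delta/3}$. The same relation holds for the fourth moment of $\zeta(s)$, where Heath-Brown \cite{HB} obtained a power saving. It also holds for the eighth moment of Dirichlet $L$-functions, whose leading term was found in \cite{CLMR}. In the sixth moments evaluated in \cite{CIS,CL} the conductor is only the cube of the size of the family.

The proof has three parts. First, we multiply $\cM(\bz)$ by the Vandermonde determinant and use its approximate symmetry in all six variables. After this, no off-diagonal main term has to be computed. Second, Luo's identity \cite{Luo}, Voronoi summation and the large sieve, which are the tools of \cite{Y}, save a power of $K$ unless all six Dirichlet polynomials have length close to $K$. Third, in the remaining case we express the off-diagonal term through a positive measure on $SL_3(\Z)\backslash SL_3(\R)$. This measure is almost invariant under a two-dimensional unipotent group and has little mass near the cusp. It is therefore equidistributed, by the effective Ratner theorem in the preprint \cite{LMWY} of Lindenstrauss, Mohammadi, Wang and Yang.

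The idea of evaluating a mean value of $L$-functions by applying Ratner's theorem to the centralizer of a regular nilpotent element is due to Nelson and Venkatesh \cite{NV}. Their theorem concerns compact quotients and has no rate of convergence.

\section{Auxiliary statements}

The letters $Y,Z,H,M,L$ denote fixed small positive powers of $K$, and all other size parameters are at most $K^{O(1)}$. \emph{Negligible} means $O_A(K^{-A})$ for every $A$. We write $r\sim R$ for $R\le r<2R$, and $a=Y^{O(1)}$ for $\log a=O(\log Y)$. Exponents written $O(1)$ do not depend on the powers of $K$ chosen.

Consider an open set in $\R^d$ defined by conditions $p_i>0$ or $p_i\ne0$. A smooth function on it is \emph{$Y$-tame} if the coordinates and the $1/p_i$ are $\ll Y^{O(1)}$ on its support, and its derivatives of order $j$ are $\ll_jY^{O(j+1)}$. By Fourier expansion, a tame function on a product is, up to a negligible error, a sum of $\ll Y^{O(1)}$ products of tame functions. We call this separation of variables.

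For $\by\in(0,\infty)^3$ put $[\by]=y_1y_2y_3$ and
\[
\mathcal D=\prod_{1\le i<j\le3}\Big(y_i\frac{\partial}{\partial y_i}-y_j\frac{\partial}{\partial y_j}\Big).
\]
A function $V$ is \emph{$Y$-admissible} if $V=\mathcal DV_0$ with $V_0$ a $Y$-tame function on $(0,\infty)^3$. Note that $\mathcal D$ commutes with dilations and with multiplication by functions of $[\by]$.

For $r\ge1$ and $\eta,x\in\Z^2$, let $\varrho_r(\eta,x)$ be the sum of the positive integers $a$ such that $a\mid(r,\eta,x)$ and $ar\mid\eta\cdot x$. It has period $r$ in each coordinate.

\begin{Le}\label{selfdual}
For $v\in\Z^2$ and $v^\perp=(v_2,-v_1)$,
\[
\sum_{x\bmod r}\varrho_r(\eta,x)\,e(\pm v\cdot x/r)=r\,\varrho_r(\eta,v^\perp).
\]
\end{Le}
\begin{proof}
Acting by $SL_2(\Z)$, we may assume that $\eta_2=0$. Put $g=(r,\eta_1)$. Then $\varrho_r(\eta,\cdot)=\sum_{a\mid g}a\mathbf 1_{\Lambda_a}$, where $\Lambda_a=(ar/g)\Z\times a\Z$. The Fourier transform of $a\mathbf 1_{\Lambda_a}$ at $v$ is $r(g/a)\mathbf 1_{\Lambda_{g/a}}(v^\perp)$.
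\end{proof}

For $\bn,\bn'\in\Z^3$ we always write $\ell=n_1n_2n_3$ and $\ell'=n_1'n_2'n_3'$. Let $\kappa(m;\bn)$ be the number of factorizations $m=ab$ into positive integers with $a\mid(n_1,n_2)$ and $b\mid(n_1n_2/a^2,n_3)$. It vanishes unless $m^2\mid\ell$ and $m\mid n_in_j$ for all $i\ne j$. The Hecke relations give
\begin{equation}\label{hecke}
\lambda_f(n_1)\lambda_f(n_2)\lambda_f(n_3)=\sum_m\kappa(m;\bn)\lambda_f(\ell/m^2).
\end{equation}
Let $v=(r,d)\ne0$ be an integer row, let $m=\gcd(r,d)$, and let $\gamma\in SL_2(\Z)$ have bottom row $v/m$. Put $\ip{v,\theta}=r\theta+d$ and
\[
\cS(v,\theta;\bn)=m\,\kappa(m;\bn)\,e(\ell m^{-2}\gamma\theta).
\]
For $r\ge1$ let $\cS_r(d;\bn)$ be the value at $\theta=\infty$. Then
\begin{equation}\label{recip}
\cS(v,\theta;\bn)=\cS_r(d;\bn)\,e\Big(-\frac{\ell}{r\ip{v,\theta}}\Big).
\end{equation}

The first identity below is a form of the self-duality of the cubic Gaussian \cite{EKP,KP}. The second extends Luo's identity \cite{Luo} for the Kloosterman sum $S(n,n';c)$.

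\begin{Le}\label{arith}
The function $\cS_r(d;\bn)$ has period $r$ in all four variables, and
\begin{equation}\label{voronoi}
\sum_{d,\bn\bmod r}\cS_r(d;\bn)\,e\Big(\frac{dd^*+\bn\cdot\bn^*}r\Big)=r^2\cS_r(d^*;n_1^*,n_3^*,n_2^*).
\end{equation}
Moreover, for $C\ge1$,
\begin{multline}\label{luo}
e\Big(\mp\frac{\ell+\ell'}C\Big)\sum_{cmm'=C}\kappa(m;\bn)\kappa(m';\bn')\frac{S(\ell/m^2,\ell'/m'^2;c)}c\\
=\frac1C\sum_{qr=C}\ \sum_{d\bmod r}\cS_r(d;\bn)\overline{\cS_r(d\pm q;\bn')}.
\end{multline}
\end{Le}
\begin{proof}
We claim that
\begin{equation}\label{Srho}
\cS_r(d;\bn)=\sum_{j\bmod r}\varrho_r\big((n_2,-j),(n_1,d)\big)e(n_3j/r).
\end{equation}
Fix $a\mid(m,n_1,n_2)$ and put $b=m/a$, $j=aj_1$. The condition on $j_1$ is $(d/a)j_1\equiv n_1n_2/a^2\pmod{r/a}$. It is soluble exactly when $b\mid n_1n_2/a^2$, and then it has $b$ solutions. Their total contribution is $ab\,e(\ell m^{-2}\gamma\infty)$ if $b\mid n_3$, and zero otherwise. This proves \eqref{Srho} and the periodicity.

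Insert \eqref{Srho} into \eqref{voronoi}. The sum over $n_3$ forces $j\equiv-n_3^*$. Lemma \ref{selfdual}, applied to the sum over $(n_1,d)$, leaves
\[
r^2\sum_{n_2\bmod r}\varrho_r\big((n_2,n_3^*),(d^*,-n_1^*)\big)e(n_2n_2^*/r).
\]
By \eqref{Srho} this is the right side of \eqref{voronoi}.

For \eqref{luo}, consider pairs of integer rows $(v,v')$ of determinant $C$, and define $\theta\in\mathbb Q\cup\{\infty\}$ by $\ip{v'-v,\theta}=0$. The product $\cS(v,\theta;\bn)\overline{\cS(v',\theta;\bn')}$ depends only on the $SL_2(\Z)$-orbit of the pair. We sum it over the orbits in two ways. The representatives $(r,d),(r,d+q)$ have $\theta=\infty$ and give $C$ times the right side. For the representatives $m(c,d_0),m'(0,1)$, with $d_0$ a unit modulo $c$, we have $\theta=(m'/m-d_0)/c$. The phase of the product is then
\[
\frac{\ell m^{-2}\overline{d_0}+\ell'm'^{-2}d_0}c-\frac{\ell+\ell'}C .
\]
This proves \eqref{luo} with the upper signs. For the lower signs, conjugate and replace $d$ by $-d$.
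\end{proof}

Let $V$ be $Y$-admissible and let $N_1,N_2,N_3\gg1$. Write $N=N_1N_2N_3$ and $\bn/\bN=(n_i/N_i)_i$. For $\psi(y)$ equal to $y$, $\sqrt y$ or $(\log y)/2\pi$, put
\begin{gather*}
T(r,d;u)=\sum_{\bn}V(\bn/\bN)\,\cS_r(d;\bn)\,e(u\psi(\ell/N)),\\
\cI_\psi(R,U)=\frac1{N^2}\sum_{r\sim R}\ \sum_{d\bmod r}\int_{|u|\sim U}|T(r,d;u)|^2du .
\end{gather*}

\begin{Le}\label{mean}
There are $U_0,U_1=Y^{O(1)}$ with the following properties.

\textup{(a)} Let $U\ge U_0$ and let $\psi,\psi'$ be two of the above functions. Up to a negligible error, $\cI_\psi(R,U)\ll Y^{O(1)}\max\cI_{\psi'}(R,U')$, where $U'/U=Y^{O(1)}$.

\textup{(b)} For $U\ge U_0$,
\[
\cI_\psi(R,U)\ll Y^{O(1)}\Big(\frac{R^2U}N+\frac{(RU)^3}{N^2}\Big).
\]

\textup{(c)} If $|u|\le U_0$ and two of the $N_i$ exceed $rU_1$, then $T(r,d;u)$ is negligible.

\textup{(d)} If $Z\ge Y$ and $N_i/K=Z^{O(1)}$ for all $i$, then
\[
\frac1{N^2}\sum_{r\le KZ^{O(1)}}\ \sum_{d\bmod r}\int_{|u|\le U_0}|T(r,d;u)|^2du\ll\frac{Z^{O(1)}}K.
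\]
\end{Le}
\begin{proof}
For (a), integrate $T$ against a function $h$ with $\|h\|_2=1$ supported on $|u|\sim U$. This replaces $e(u\psi(y))$ by $\chi(y)\int h(u)e(u\psi(y))du$, where $\chi$ is a redundant tame cutoff. As a function of $\psi'(y)$, this has $L^2$-norm $\ll Y^{O(1)}$. By integration by parts, its Fourier transform at $u'$ is negligible unless $|u'|/U=Y^{O(1)}$. Plancherel's theorem and Cauchy's inequality give (a).

Poisson summation in $\bn$, Parseval's identity in $d$ and \eqref{voronoi} give
\begin{gather}
\frac1{N^2}\sum_{d\bmod r}|T(r,d;u)|^2=\frac1{r^3}\sum_{d\bmod r}\Big|\sum_{\bn\in\Z^3}\cS_r(d;n_1,n_3,n_2)I(\bn)\Big|^2,\label{dual}\\
I(\bn)=\int V(\by)\,e\big(u\psi([\by])-\xi\cdot\by\big)d\by,\qquad\xi_i=n_iN_i/r.\notag
\end{gather}
If $n_i=n_j=0$ with $i\ne j$, then $I(\bn)=0$, because $V$ is in the image of $y_i\partial_i-y_j\partial_j$.

Let $|u|\le U_0$. Then $I(\bn)$ is negligible unless all $|\xi_i|\le U_1$, and (c) follows. In (d) we may therefore assume that $r/K=Z^{O(1)}$ and $n_i\ll Z^{O(1)}$. Since $m$ divides a nonzero product $n_in_j$, we have $\cS_r\ll Z^{O(1)}$. So \eqref{dual} is $\ll Z^{O(1)}r^{-2}$, which gives (d).

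For (b) we may take $\psi=(\log y)/2\pi$, by (a), after enlarging $U_0$. Then $I(\bn)$ is negligible unless $|n_i|N_i/RU=Y^{O(1)}$ for all $i$. Restrict $\bn$ to this range and fix the signs of the $n_i$. Apply Mellin inversion to $V$ on the lines $\Re s_j=1/2$, and use
\[
\int_0^\infty y^{-1/2+i\tau}e(\mp\xi y)\,dy=\xi^{-1/2-i\tau}c_\pm(\tau),\qquad\xi>0,\quad|c_\pm(\tau)|\le1 .
\]
This separates $r$ from $\bn$. Grouping the pairs $(r,d)$ by their greatest common divisor $m$, we bound $\cI_\psi(R,U)$ by
\[
\frac{Y^{O(1)}}N\sum_m\sum_{c\le2R/m}\ \sum_{\substack{a\bmod c\\(a,c)=1}}\int_{-2U}^{2U}\Big|\sum_{n\le N^*/m^2}\frac{b(m,n)}{n^{1/2+iu}}e\Big(\frac{an}c\Big)\Big|^2du,
\]
where $b(m,n)\ll K^\varepsilon$ and $N^*=Y^{O(1)}(RU)^3/N$. By the hybrid large sieve of Gallagher, in the form \cite[Lemma 3.1]{Y}, each $m$ contributes $\ll K^\varepsilon(R^2U+N^*)/m^2$ to the sum. This proves (b).
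\end{proof}

Let $\Gamma=SL_3(\Z)$ and $X=\Gamma\backslash SL_3(\R)$, with its invariant probability measure. For $x=\Gamma g$, let $s_1\le s_2\le s_3$ be the successive minima of the lattice of rows $\Z^3g$, and put $\hgt(x)=s_3/s_1$. Define
\[
\su(s,t)=\begin{pmatrix}1&0&0\\s&1&0\\t+s^2/2&s&1\end{pmatrix},\qquad a_M=\operatorname{diag}(M^{-1},1,M).
\]
The matrices $\su(s,t)$ form a group $\mathsf U\cong\R^2$, and $a_M\su(s,t)a_M^{-1}=\su(Ms,M^2t)$. Let $\mathsf H\cong SO(2,1)^\circ$ be the group generated by the $\su(s,0)$ and their transposes.

We use \cite[Theorem 1.1]{LMWY}, which after transposition reads as follows. \emph{There are $A,c>0$ and a Sobolev norm $\mathcal N$ with the following property. Let $x$ lie in a fixed compact subset of $X$, let $E$ be large enough, and let $M\ge E^A$. Then either}
\begin{equation}\label{ratner}
\Big|\int_0^1\Theta(x\su(s,0)a_M^{-1})\,ds-\int_X\Theta\Big|\le\mathcal N(\Theta)E^{-c}\quad\text{\emph{for all }}\Theta\in C_c^\infty(X),
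\end{equation}
\emph{or $x$ is within $E^A(\log M)^AM^{-2}$ of a periodic $\mathsf H$-orbit of volume at most $E$.}

\begin{Le}\label{equi}
There is $c_0>0$ such that for all $x\in X$ and $\Theta\in C_c^\infty(X)$,
\[
\mathcal A_M\Theta(x):=\int_{[0,1]^2}\Theta(x\su(s,t)a_M^{-1})\,ds\,dt=\int_X\Theta+O\big(\mathcal N(\Theta)\hgt(x)^{O(1)}M^{-c_0}\big).
\]
\end{Le}
\begin{proof}
First let $x=\Gamma g$ with $g$ bounded. Suppose that $g'$ is bounded and $\Gamma g'\mathsf H$ is periodic of volume at most $E$. Its discriminant is $\ll E^{O(1)}$ by \cite[Proposition 17.1]{EMV}. So there are $\ll E^{O(1)}$ possibilities for the rational subspace $\operatorname{Ad}(g')\operatorname{Lie}\mathsf H$. The curve $t\mapsto\operatorname{Ad}(g\su(0,t))\operatorname{Lie}\mathsf H$ is injective and has nonzero speed. Hence \eqref{ratner} holds for $x\su(0,t)$ for all $t\in[0,1]$ outside a set of measure $\ll E^{O(1)}/M$. Taking $E$ to be a small power of $M$ proves the lemma on compact sets.

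For general $x$ and an integer $b\ge2$ we have
\[
\mathcal A_M\Theta(x)=b^{-3}\sum_{0\le i<b}\ \sum_{0\le j<b^2}\mathcal A_{M/b}\Theta\big(x\su(i/b,j/b^2)a_b^{-1}\big).
\]
Regard this as one step of a random walk. Let $\Upsilon=s_1^{-c'}+(s_1s_2)^{-c'}$ with $c'>0$ small. The contraction inequality for this height function (\cite[\S5]{EMM}, \cite[\S4.1]{LMWY}) states that
\[
\int_0^1\Upsilon(x\su(s,0)a_b^{-1})\,ds\le\varepsilon\Upsilon(x)+O_b(1)\qquad(b\ge b(\varepsilon)).
\]
Bounded right translations change $\Upsilon$ by bounded factors. So for a fixed large $b$, one step at least halves the mean of $\Upsilon$ outside a fixed compact set. The probability of avoiding this set for $n$ steps is thus $\ll2^{-n}\Upsilon(x)$. Stop the walk at its first visit to the set, or after $\frac12\log_bM$ steps, and apply the compact case.
\end{proof}

\section{The off-diagonal term}

Let $W$ be $Y$-tame and supported in a fixed compact subset of $(0,\infty)\times\R$. Put
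\[
\mathcal H(x,y)=\sum_k\int W\Big(\frac kK,\frac tK\Big)(-1)^kJ_{2k-1}(x)e^{-ity}dt.
\]
Let $V,V'$ be $Y$-admissible and let $N_1N_2N_3=N_1'N_2'N_3'=N$. The Petersson formula will lead to the sum
\begin{multline}\label{Odef}
\cO=\frac1{K^2N}\sum_{\bn,\bn'}V(\bn/\bN)\overline{V'(\bn'/\bN')}\sum_{c,m,m'}\kappa(m;\bn)\kappa(m';\bn')\\
\times\frac{S(\ell/m^2,\ell'/m'^2;c)}c\,\mathcal H\Big(\frac{4\pi\sqrt{\ell\ell'}}{cmm'},\log\frac\ell{\ell'}\Big).
\end{multline}

\begin{Le}\label{offdiag}
Up to a negligible error, $\cO$ is a sum of $\ll Y^{O(1)}$ expressions $\sum_{q,r}\cO(q,r)$, where $qr\le Y^{O(1)}N/K^2$ and
\begin{multline}\label{Oqr}
\cO(q,r)=\frac1{N\sqrt{qrN}}\sum_{d\bmod r}\sum_{\bn,\bn'}V(\bn/\bN)\overline{V'(\bn'/\bN')}\,\cS_r(d;\bn)\overline{\cS_r(d\pm q;\bn')}\\
\times e\Big(\pm\frac{N\Delta^2}{qr}\Big)\,g\Big(\frac{qrK^2}N,K\Delta\Big).
\end{multline}
Here $\Delta=\sqrt{\ell/N}-\sqrt{\ell'/N}$, the function $g$ is $Y$-tame on $\R^2$, and $V,V'$ are new $Y$-admissible functions. If $T,T'$ are the corresponding sums with $\psi(y)=\sqrt y$, then up to a negligible error
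\begin{equation}\label{Obound}
\cO(q,r)\ll\frac{Y^{O(1)}}{N^2}\sum_{d\bmod r}\int_{|u|\le Y^{O(1)}N/(qrK)}|T(r,d;u)T'(r,d\pm q;u)|\,du.
\end{equation}
\end{Le}
\begin{proof}
The terms with $x<1$ are negligible, since $|J_{2k-1}(x)|\le(x/2)^{2k-1}$. For $x\ge1$ use
\[
(-1)^kJ_{2k-1}(x)=-\frac1\pi\int_{-\pi/2}^{\pi/2}\sin(x\cos s)e^{i(2k-1)s}ds.
\]
Put $\check W(a,b)=\iint W(\alpha,\beta)e^{i(a\alpha+b\beta)}d\alpha\,d\beta$. By Poisson summation in $k$, up to a negligible error,
\[
\mathcal H(x,y)=-\frac{K^2}\pi\int\sin(x\cos s)e^{-is}\check W(2Ks,-Ky)\,ds,
\]
and we may truncate smoothly to $s,y\ll Y^{O(1)}/K$. All moments of $\check W$ in its first variable vanish, since $W=0$ near $\alpha=0$. Taylor expansion at $s=0$ therefore shows that $\mathcal H$ is negligible unless $K^2/x\le Y^{O(1)}$.

Substitute $\sigma=2K\sin(s/2)$, so that $x\cos s=x-x\sigma^2/2K^2$, and use
\[
\int e^{\mp i\sigma^2/2a}h(\sigma)\,d\sigma=e^{\mp i\pi/4}\sqrt{2\pi a}\int\hat h(u)e^{\pm2\pi^2iau^2}du .
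\]
Up to a negligible error this gives
\[
\mathcal H(x,y)=K^2x^{-1/2}\sum_\pm e^{\mp ix}g_\pm(K^2/x,Ky)
\]
with $g_\pm$ tame on $\R^2$. Now apply \eqref{luo} and note that $\ell+\ell'-2\sqrt{\ell\ell'}=N\Delta^2$. The remaining weight is a tame function of $qrK^2/N$, $K\Delta$ and $\ell/N$. Separating the last variable and absorbing it into $V$ gives \eqref{Oqr}.

The Fourier transform in $\Delta$ of the second line of \eqref{Oqr} is $\ll Y^{O(1)}\sqrt{qr/N}$, by the second derivative test. It is negligible for $|u|>Y^{O(1)}N/(qrK)$, by integration by parts. This gives \eqref{Obound}.
\end{proof}

\section{A measure on the space of lattices}

Let $\Phi(\theta,\omega,\by,\by')$ be a function on the set
\[
\theta\in\R,\qquad\omega\in\R^2,\qquad\ip{\omega,\theta}\ne0,\qquad\by,\by'\in(0,\infty)^3.
\]
For $w\in\Z^2$ define
\[
\cC_w(\Phi)=\frac1{K^5}\sum_v\sum_{\bn,\bn'}\int\cS(v,\theta;\bn)\overline{\cS(v+w,\theta;\bn')}\,\Phi\Big(\theta,\frac vK,\frac\bn K,\frac{\bn'}K\Big)d\theta.
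\]
We use $(\theta,\omega)$ as coordinates on an open subset of $SL_2(\R)$, by means of
\[
h_0(\theta,\omega)=\begin{pmatrix}\omega_2&\theta/\ip{\omega,\theta}\\-\omega_1&1/\ip{\omega,\theta}\end{pmatrix}.
\]
This matrix sends the point $0$ to $\theta$, and $\omega h_0=(0,1)$.

Let $\varphi\ge0$ be a function on $SL_2(\R)$ and put $\Psi(h)=\sum_{\gamma\in SL_2(\Z)}\varphi(\gamma h)$. For finitely supported coefficients $c(\bn)$, put $b(m,n)=\sum_{\ell=m^2n}c(\bn)\kappa(m;\bn)$. The substitution $\alpha=\gamma\theta$ gives
\begin{multline}\label{unfold}
\sum_v\int\Big|\sum_\bn c(\bn)\cS(v,\theta;\bn)\Big|^2\varphi\big(h_0(\theta,v/K)\big)\frac{d\theta}{\ip{v,\theta}^2}\\
=\sum_m\int_0^1\Big|\sum_nb(m,n)e(n\alpha)\Big|^2\,\Psi\begin{pmatrix}m/K&\alpha K/m\\0&K/m\end{pmatrix}d\alpha.
\end{multline}

\begin{Le}\label{apriori}
Let $\Phi$ be $Z$-tame and $|w|\le Z^{O(1)}$. Then $\cC_w(\Phi)\ll Z^{O(1)}$. If $\Phi$ vanishes whenever $[\by]=[\by']$, then $\cC_w(\Phi)\ll Z^{O(1)}/K$.
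\end{Le}
\begin{proof}
Separate variables, and apply Cauchy's inequality and \eqref{unfold} with $\Psi\ll Z^{O(1)}$. Since $\sum_{m,n}|b(m,n)|^2\ll Z^{O(1)}K^3$, the first bound follows.

For the second, write $\Phi=([\by]-[\by'])\ip{\omega,\theta}^{-2}\Phi_1$ with $\Phi_1$ tame. The phase of $\cS\overline{\cS}$ has $\theta$-derivative
\[
\frac\ell{\ip{v,\theta}^2}-\frac{\ell'}{\ip{v+w,\theta}^2}=K\frac{[\by]-[\by']}{\ip{\omega,\theta}^2}+E,
\]
where $E\Phi_1$ is tame. Integrate by parts and use the first bound.
\end{proof}

Let $\mathsf P\subset SL_3(\R)$ be the group of matrices
\[
p=l^{1/3}\begin{pmatrix}h&b\\0&1\end{pmatrix},\qquad h=h_0\begin{pmatrix}1/l&0\\0&1\end{pmatrix},\quad h_0\in SL_2(\R),\ b\in\R^2,\ l>0 .
\]
In the coordinates $(b,\theta,\omega,l)$ its left Haar measure is
\[
dp=\frac{db\,dh}{(\det h)^3}=\frac{db\,d\theta\,d\omega\,dl}{\ip{\omega,\theta}^2}.
\]
Every $g$ with $g_{33}>0$ is uniquely of the form $p\su$ with $\su\in\mathsf U$, and $dg=dp\,d\su$ is a Haar measure on $SL_3(\R)$.

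From now on $L$ is a small absolute power of $K$, $M$ is a small absolute power of $L$, and $Y$ is a small power of $M$. We choose them so that errors of the form $L^{O(1)}/K+M^{O(1)}/L$ below are $O(L^{-1/2})$.

Let $A$ be $Y$-tame on $(0,\infty)^2$. Attach to it the homogeneous function
\[
V_A(\by)=a_1a_2A(a_1,a_2),\qquad a_1=y_1[\by]^{-1/3},\quad a_2=[\by]^{1/3}/y_3 .
\]
For a tame function $\varphi$ on $\mathsf P$, put $\varphi_w(\theta,\omega,l)=\int\varphi\,e(-wb)\,db$ and
\[
\nu(\varphi)=\sum_w\cC_w\Big(V_A(\by)\overline{V_A(\by')}\,\frac{\varphi_w(\theta,\omega,[\by])}{\ip{\omega,\theta}^2}\,\chi_1\Big(\frac{[\by']}{[\by]}\Big)\Big).
\]
Here $\chi_1\in C_c^\infty(0,\infty)$ is fixed with $\chi_1(1)=1$. The sum is truncated to $|w|\le M^{O(1)}$, beyond which $\varphi_w$ is negligible.

We now realize $\nu$ by a $\Gamma$-invariant measure. For a column $\sx$ and a row $\sy$ with $\sy\sx=0$, put $\sigma=(\sx_1/\sx_3,\ \sx_2/\sx_3,\ -\sy_2/\sy_1)$. A function $F$ on $(0,\infty)^2\times\R^3$ is \emph{of type $A$} if
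\[
F(a,\sigma)=A(a)B(\sigma)+L^2K^{-1}F_1(a,\sigma),
\]
where $B$ and $F_1$ are $M$-tame and $\|B\|_2=1$. Define
\begin{gather*}
f_F(\sx,\sy)=K^{-1/2}L^{-3/2}F\Big(\frac{\sx_3}K,\frac{\sy_1}K,\frac{K\sigma}L\Big)e\big(-K(\sigma_2+\sigma_3)\big),\\
\phi_F(g)=\sum_{\substack{\sx,\sy\in\Z^3\setminus\{0\}\\ \sy\sx=0}}\Big(\sum_{a\mid(\sx,\sy)}a\Big)f_F(g^{-1}\sx,\sy g),
\end{gather*}
where $f_F=0$ unless $\sx_3,\sy_1>0$. The sum is locally finite and left $\Gamma$-invariant. So $d\mu=|\phi_F(g)|^2dg$ is a positive measure on $X$.

For functions $\varphi$ on $\mathsf P$ and $\chi$ on $\mathsf U$, extend $p\su\mapsto\varphi(p)\chi(\su)$ by zero to $SL_3(\R)$. Let $\Theta[\varphi,\chi]$ be the sum of its left $\Gamma$-translates.

\begin{Le}\label{lift}
Let $F$ be of type $A$ and let $\varphi$ be $M$-tame. Let $\chi$ be bounded and supported in $\|\su\|\le M^{O(1)}$. Then
\[
\int_X\Theta[\varphi,\chi]\,d\mu=\nu(\varphi)\int_{\mathsf U}\chi+O(L^{-1/2}).
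\]
\end{Le}
\begin{proof}
For $\su=\su(s,t)$, the map $(\sx,\sy)\mapsto(\su^{-1}\sx,\sy\su)$ fixes $\sx_3$ and $\sy_1$ when $\sigma=0$. Up to terms of second order it sends $\sigma$ to $(\sigma_1,\sigma_2-s\sigma_1,\sigma_3+s\sigma_1)$. This linear map preserves both volume and $\sigma_2+\sigma_3$. Since $\sigma\ll M^{O(1)}L/K$ on the support, $\phi_F(p\su)=\phi_{F'}(p)$ with $F'$ again of type $A$. After unfolding, it is therefore enough to show that
\begin{equation}\label{onP}
\int_{\mathsf P}\varphi(p)|\phi_F(p)|^2dp=\nu(\varphi)+O\big(L^{O(1)}/K+M^{O(1)}/L\big).
\end{equation}

\emph{The Fourier expansion.} Write $\sx=(x,n_1)^T$ and $\sy=(\eta,\sy_3)$. The arithmetic weight in $\phi_F$ is then $\varrho_{n_1}(\eta,x)$. Poisson summation in $x$ and Lemma \ref{selfdual} replace it by $n_1\varrho_{n_1}(\eta,v^\perp)$, with a dual variable $v\in\Z^2$. They replace $f_F$ by $e(vb)\det h$ times its Fourier transform in $(\sigma_1,\sigma_2)$ at $vh$. Put $\xi=vh/K$. This transform is negligible unless $\xi$ is close to $(0,1)$.

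Write $v=m(0,1)\gamma$ and $\eta=\eta'\gamma$. The weight vanishes unless $m\eta_1'=n_1n_2$ with $n_2\in\Z$. In that case $\varrho_{n_1}(\eta,v^\perp)$ is the sum of the divisors $a$ of $(m,n_1,n_2,n_1n_2/m,\eta_2')$. Poisson summation in $\eta_2'\in a\Z$ produces $\sum_{n_3}\kappa(m;\bn)$ times an integral against $e(-n_3\eta_2'/m)$.

In this integral we change variable to $\sigma_3=-(\eta h)_2/(\eta h)_1$, using
\[
-\frac{\eta_2'}{\eta_1'}=\gamma h\sigma_3=\gamma\theta+\frac{m^2\sigma_3}{lK^2\xi_2(\xi_2+\xi_1\sigma_3)},\qquad(\eta h)_1=\frac{n_1n_2}{lK(\xi_2+\xi_1\sigma_3)}.
\]
Put $\by=\bn/K$ and rescale $\sigma$ by $L/K$. Up to a negligible error we obtain
\[
\phi_F(p)=K^{-5/2}\sum_v\sum_\bn e(vb)\,\cS(v,\theta;\bn)\,\mathcal J,
\]
where, with $\xi_2'=\xi_2+\xi_1\sigma_3L/K$,
\begin{multline*}
\mathcal J=L^{3/2}\frac{y_1^2y_2}{l^2}\int_{\R^3}F\Big(\frac{y_1}{l^{1/3}},\frac{y_1y_2}{l^{2/3}\xi_2'},\sigma\Big)\\
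\times e\Big(L\xi_1\sigma_1+L(\xi_2-1)\sigma_2+L\Big(\frac{[\by]}{l\xi_2\xi_2'}-1\Big)\sigma_3\Big)\frac{d\sigma}{\xi_2'^2}.
\end{multline*}
Put $\bk=(\xi_1,\ \xi_2-1,\ [\by]/(l\xi_2^2)-1)$. By integration by parts we may insert a fixed cutoff $\chi_2(\bk)$, equal to $1$ near $0$ and supported in $|\bk|\le1/2$. In particular all $n_i$ are positive. Then $\mathcal J$ differs by $K^{-1}$ times an $L$-tame function from
\[
\mathcal J_0(v/K,\by;h)=L^{3/2}\frac{y_1^2y_2}{l^2\xi_2^2}A\Big(\frac{y_1}{l^{1/3}},\frac{y_1y_2}{l^{2/3}\xi_2}\Big)\hat B(-L\bk)\chi_2(\bk).
\]

\emph{The mean square.} Open the square in \eqref{onP}, call the second vector $v+w$, and integrate over all coordinates of $p$ except $\theta$. The result has the form $\sum_w\cC_w(\Phi_w)$. By Lemma \ref{apriori}, at a cost of $L^{O(1)}/K$ we may replace $\mathcal J$ by $\mathcal J_0$, and $(v+w)/K$ by $\omega=v/K$ inside $\mathcal J_0$. By the same lemma, only the values of $\Phi_w$ on $[\by]=[\by']$ matter.

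On that set the two factors $\mathcal J_0$ have the same $\bk$. For fixed $\omega$ and $[\by]$ we may use $(\theta,\bk)$ as coordinates for $h$, and
\[
dh=\frac{\xi_2^2\,d\theta\,d\bk}{[\by]\ip{\omega,\theta}^2}.
\]
Hence $\Phi_w=\int G(\bk)L^3|\hat B(-L\bk)|^2d\bk$, where $G$ is $M$-tame in $\bk$ and in the other variables. Since $l=[\by]$ at $\bk=0$,
\[
G(0)=V_A(\by)\overline{V_A(\by')}\,\varphi_w(\theta,\omega,[\by])\ip{\omega,\theta}^{-2}.
\]
As $\|\hat B\|_2=1$, the difference $\Phi_w-G(0)$ is $L^{-1}$ times an $M$-tame function. Lemma \ref{apriori} now gives \eqref{onP}.
\end{proof}

\section{The mass near the cusp}

Call $A$ \emph{admissible} if $V_A(\by)\chi([\by])$ is $Y$-admissible for every fixed $\chi\in C_c^\infty(0,\infty)$. Fix $\chi_0\in C_c^\infty(\R^2)$ with $\chi_0\ge0$ and $\sum_{j\in\Z^2}\chi_0(b+j)=1$. Then $\hat\chi_0(w)=\delta_{w,0}$ for $w\in\Z^2$.

\begin{Le}\label{cusp}
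If $A$ is admissible and $F$ is of type $A$, then for $1\le E\le M$,
\[
\mu\{x:\ E\le\hgt(xa_M)\le M^{O(1)}\}\ll Y^{O(1)}E^{-1/2}.
\]
\end{Le}
\begin{proof}
Let $X(S)$ be the set of $x$ for which the successive minima of $xa_M$ satisfy $s_i\sim S_i$. Here $S_i=M^{O(1)}$ and $S_1S_2S_3\asymp1$. We first show that
\begin{equation}\label{half}
\mu(X(S))\ll Y^{O(1)}S_1/S_2+L^{-1/2}.
\end{equation}

Let $\Gamma g\in X(S)$. Using a reduced basis and sieving out common factors, we find $\gg S_3^3$ primitive vectors $\sy\in\Z^3ga_M$ with $|\sy_1|,|\sy_2|\le\sy_3$ and $s_3<\sy_3\ll S_3$. Each is the last row of a matrix $\gamma ga_M=p'\su'$, with $\gamma\in\Gamma$, $\su'$ bounded and $l'\asymp S_3^3$. The shortest vector of the lattice is not proportional to $\sy$. It therefore gives a nonzero vector of length $\ll S_1/S_3$ in $\Z^2h'$.

Now $\gamma g=p\su$, where $p=p'a_M^{-1}$ and $\su=a_M\su'a_M^{-1}$. Thus $\su$ lies in a box of measure $\ll M^3$. Also $l\asymp l_0:=(S_3/M)^3$ and $h=h'\operatorname{diag}(M^2,M)$. So $\Z^2h_0$ has a primitive vector $(\xi_1,\xi_2)$ with
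\begin{equation}\label{box}
\xi_1\ll S_1S_3^2/M,\qquad\xi_2\ll MS_1/S_3.
\end{equation}

Choose a smooth function $0\le\Psi\le1$ on $SL_2(\Z)\backslash SL_2(\R)$ which equals $1$ at all these $h_0$, and is supported on lattices satisfying \eqref{box} with larger constants. We can arrange that $\Psi$ is the sum of the translates of an $M$-tame function $\varphi'\ge0$. Put $\varphi=\chi_0(b)\varphi'(h_0)\chi_3(l/l_0)^2$, with a fixed cutoff $\chi_3$ equal to $1$ on the range above. Lemma \ref{lift} gives
\begin{equation}\label{count}
S_3^3\,\mu(X(S))\ll M^3|\nu(\varphi)|+L^{-1/2}.
\end{equation}

Only $w=0$ occurs in $\nu(\varphi)$. By Lemma \ref{apriori}, up to $O(M^{O(1)}/K)$ it equals $K^{-3}$ times \eqref{unfold} with $c(\bn)=V_A(\bn)\chi_3(\ell/N)$ and $N=K^3l_0$. These are $Y$-admissible coefficients with all $N_i=N^{1/3}$.

The primitive vectors of the lattice in \eqref{unfold} are $\pm(cm/K,\ (c\alpha-a)K/m)$ with $(a,c)=1$ and $c\ge0$. If $c=0$, then \eqref{box} forces $m\gg K/M$, and such $m$ contribute $O(M^{O(1)}/K)$. If $c\ge1$, put $r=cm$ and $\alpha=a/c+m^2u/N$. Then \eqref{box} becomes
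\[
r\ll N^{1/3}S_1S_3,\qquad r|u|\ll N^{2/3}S_1.
\]
The contribution of these terms is at most $l_0N^{-2}\sum_{r,d}\int|T(r,d;u)|^2du$ over this range, with $\psi(y)=y$. Parts (b) and (d) of Lemma \ref{mean} give
\[
\nu(\varphi)\ll Y^{O(1)}l_0(S_1^2S_3+S_1^3)+M^{O(1)}/K.
\]
Since $S_1^3\ll S_1^2S_3\asymp S_1/S_2$, this and \eqref{count} prove \eqref{half}.

Next let $J$ be the antidiagonal matrix with entries $1,-1,1$, and put $\iota(g)=Jg^{-T}J^{-1}$. This involution preserves $\Gamma$ and fixes $a_M$. It replaces the successive minima $s_i$ by quantities $\asymp1/s_{4-i}$. The substitution $(\sx,\sy)\mapsto(J\sy^T,\sx^TJ^{-1})$ interchanges $\sx_3$ and $\sy_1$, and sends $\sigma$ to $(-\sigma_1+\sigma_2\sigma_3,\sigma_3,\sigma_2)$. Hence $\phi_F\circ\iota=\phi_{F'}$, where $F'$ is of type $A'(a_1,a_2)=A(a_2,a_1)$.

The function $A'$ is admissible, because $V_{A'}(\by)=V_A(1/y_3,1/y_2,1/y_1)$. So \eqref{half} also holds with $S_2/S_3$ in place of $S_1/S_2$. The smaller of these two ratios is at most $(S_1/S_3)^{1/2}$. Summing over dyadic $S_i$ completes the proof.
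\end{proof}

\section{Estimation of the off-diagonal term}

\begin{Le}\label{key}
There is an absolute $\delta_0>0$ with the following property. Let $Y\le Z$ be sufficiently small powers of $K$. Let $V,V'$ be $Y$-admissible, let $\Phi(\theta,\omega,l,l')$ be $Z$-tame, and let $|w|\le Z^{O(1)}$. Then
\[
\cC_w\big(V(\by)\overline{V'(\by')}\Phi(\theta,\omega,[\by],[\by'])\big)\ll\delta_{w,0}Y^{O(1)}\int|\Phi(\theta,\omega,l,l)|\,d\theta\,d\omega\,dl+K^{-\delta_0}.
\]
\end{Le}
\begin{proof}
Write $V=\mathcal DV_0$ and separate the variable $[\by]$ from $(a_1,a_2)$ in $V_0$. Do the same for $V'$, absorb the functions of $[\by]$ and $[\by']$ into $\Phi$, and polarize. This reduces the lemma to the case $V=V'=V_A$ with $A$ admissible. By Lemma \ref{apriori}, the quantity to be estimated is then $\nu(\varphi)+O(Z^{O(1)}/K)$, where
\[
\varphi=\chi_0(b)e(wb)\ip{\omega,\theta}^2\Phi(\theta,\omega,l,l).
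\]

Fix $F$ of type $A$ and a bump function $\chi$ on $\mathsf U$ of integral $1$. Put $\Theta=\Theta[\varphi,\chi]$. Then $\mathcal N(\Theta)$ and $\|\Theta\|_\infty$ are $\ll Z^{O(1)}$, and $\int_X\Theta$ is a constant multiple of $\delta_{w,0}\int\Phi(\theta,\omega,l,l)$.

The function $x\mapsto\mathcal A_M\Theta(xa_M)$ is an average of right translates of $\Theta$ by elements of $\mathsf U$. It therefore equals $\Theta[\varphi,\chi']$ with $\int\chi'=1$, and Lemma \ref{lift} gives
\[
\nu(\varphi)=\int_X\mathcal A_M\Theta(xa_M)\,d\mu(x)+O(L^{-1/2}).
\]
On the support of the integrand, $\hgt(xa_M)\le M^{O(1)}$. Where $\hgt(xa_M)\le H$ we use Lemma \ref{equi}, and Lemma \ref{cusp} with $E=1$. Elsewhere we bound the integrand by $\|\Theta\|_\infty$ and use Lemma \ref{cusp} with $E=H$. The result is
\[
\nu(\varphi)\ll Y^{O(1)}\Big|\int_X\Theta\Big|+Z^{O(1)}\big(H^{O(1)}M^{-c_0}+H^{-1/2}\big).
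\]
Take $H$ to be a small absolute power of $M$.
\end{proof}

\begin{Le}\label{final}
There is an absolute $\delta_1>0$ with the following property. If $Y$ is a sufficiently small power of $K$, and $N_iN_j'\ll K^2$ for all $i,j$, then the sum \eqref{Odef} satisfies $\cO\ll K^{-\delta_1}$.
\end{Le}
\begin{proof}
Put $Z=K^{2\delta_1}$, $Z_1=Z^B$ and $Z_2=Z_1^B$. We choose first $B$ large, then $\delta_1$ small, and then $Y$ so small that every factor $Y^{O(1)}$ below is at most $Z^{1/4}$. By Lemma \ref{offdiag} it suffices to show that $\sum_{q,r}\cO(q,r)\ll Y^{O(1)}/Z$.

The hypothesis implies $N\ll K^3$. Fix $q$. By Cauchy's inequality and Lemma \ref{mean}(b), the frequencies $|u|\ge U_0$ in \eqref{Obound}, summed over $r$, contribute
\begin{equation}\label{high}
\ll Y^{O(1)}\max_{R\le Y^{O(1)}N/(qK^2)}\Big(\frac R{qK}+\frac N{(qK)^3}\Big)\ll Y^{O(1)}\frac N{q^2K^3}.
\end{equation}

\emph{The case $N\le K^3/Z$.} One of the two triples, say $\bN$, has all entries $\ll K$. Its two largest entries are then $\gg(N/K)^{1/2}$. On the other hand,
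\[
r\le Y^{O(1)}N/K^2\le Y^{O(1)}Z^{-1/2}(N/K)^{1/2}.
\]
So the frequencies $|u|\le U_0$ are negligible by Lemma \ref{mean}(c), and \eqref{high} gives the required bound.

\emph{The case $N>K^3/Z$.} Now all $N_i/K$ and $N_j'/K$ are $Z^{O(1)}$. Thus $V,V'$ are $Z$-admissible as functions of $\bn/K$ and $\bn'/K$. By Lemma \ref{mean}(c), the frequencies $|u|\le U_0$ matter only if $r/K=Z^{O(1)}$, and then $q\le Z^{O(1)}$. By Lemma \ref{mean}(d), their total contribution to the right side of \eqref{Obound} is $\ll Z^{O(1)}/K$. With \eqref{high}, this disposes of $q>Z$.

Fix $q\le Z$. We must bound the sum over $r$ by $Y^{O(1)}Z^{-2}$. Split it smoothly into the ranges $r\le2K/Z_1$ and $r\ge K/Z_1$.

\emph{1) Small $r$.} By \eqref{Obound} it suffices to bound $\cI_\psi(R,U)$, for $V$ and for $V'$, when $R\le2K/Z_1$, $U\ge U_0$ and $RU\le ZK^2$. If $RU\le K^2/Z^2$, Lemma \ref{mean}(b) is enough.

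Otherwise pass to $\psi(y)=y$ by Lemma \ref{mean}(a), and substitute $u=-N/(r\ip{v,\theta})$ with $v=(r,d)$. The sum over $d\bmod r$ and the integral over $u$ become a sum over $d\in\Z$ and an integral over $0\le\theta\le1$. By \eqref{recip} and positivity, the result is $\ll Z^{O(1)}\cC_0(V\overline V\Phi)$. Here $0\le\Phi\le1$ is $Z_1$-tame and supported where
\[
\theta\ll1,\qquad\omega_1\ll1/Z_1,\qquad|\ip{\omega,\theta}|,\ l,\ l'=Z^{O(1)}.
\]
Lemma \ref{key}, with $(Z,Z_1)$ in place of $(Y,Z)$, gives the bound $Z^{O(1)}(Z_1^{-1}+K^{-\delta_0})\ll Z^{-2}$.

\emph{2) Large $r$.} By \eqref{Oqr} this part equals
\[
\frac1{K^5}\sum_r\sum_{d\bmod r}\sum_{\bn,\bn'}V\overline{V'}\,\cS_r(d;\bn)\overline{\cS_r(d\pm q;\bn')}\,G\Big(\frac rK,\frac\ell{K^3},\frac{\ell-\ell'}{K^2}\Big),
\]
with $G$ a $Z_1$-tame function on $(0,\infty)^2\times\R$. Write $G$ as a Fourier integral in its last variable, with kernel $e(\beta(\ell-\ell')/K^2)$. Truncate to $|\beta|\le Z_1^{O(1)}$, and split smoothly at $|\beta|\asymp1/Z_2$.

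For $|\beta|\ll1/Z_2$, separate the variable $\ell/K^3$. Then apply Cauchy's inequality and parts (b) and (d) of Lemma \ref{mean}, with $Z_1$ in place of $Y$ and $u=\beta N/K^2\ll K/Z_2$. This gives $Z_1^{O(1)}/Z_2\ll Z^{-2}$.

For $|\beta|\gg1/Z_2$, substitute $\beta=-K^2/(r\ip{v,\theta})$. Unfold the sum over $d\bmod r$ to $d\in\Z$ by a smooth partition of unity in $\theta$ modulo $1$. By \eqref{recip}, with $w=(0,\pm q)$,
\begin{multline*}
\cS_r(d;\bn)\overline{\cS_r(d\pm q;\bn')}\,e\Big(\frac{\beta(\ell-\ell')}{K^2}\Big)\\
=\cS(v,\theta;\bn)\overline{\cS(v+w,\theta;\bn')}\,e\Big(\frac{\pm q\ell'}{r\ip{v,\theta}\ip{v+w,\theta}}\Big).
\end{multline*}
The last factor can be absorbed into a $Z_2$-tame weight $\Phi$. So this part is $\cC_w(V\overline{V'}\Phi)$ with $w\ne0$, and Lemma \ref{key} bounds it by $K^{-\delta_0}\ll Z^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Fix $\chi\in C_c^\infty(0,\infty)$ whose Mellin transform satisfies $\tilde\chi(0)=1$, and put
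\[
G(\bz)=\prod_{i<j}(z_i-z_j)\prod_j\tilde\chi(z_j).
\]
For a function $\mathcal F(\bz)$ and $\bx\in\R^6$ write
\[
\widehat{\mathcal F}(\bx)=\frac1{(2\pi i)^6}\int_{(i\R)^6}G(\bz)\mathcal F(\bz)K^{-\bx\cdot\bz}d\bz .
\]
The function $G\cM$ is entire, and $G\cP_I$ is holomorphic for $\Re s_I>-2$. Let $\mathcal E=\cM-\sum_I\cP_I$. Moving one contour by $\pm1$ gives
\begin{equation}\label{tail}
\widehat{\mathcal E}(\bx)\ll K^{C-\max|x_j|}
\end{equation}
with an absolute constant $C$. We shall prove that
\begin{equation}\label{core}
\widehat{\mathcal E}(\bx)\ll K^{2-\delta_1/2}\qquad\text{for }\max|x_j|\le C.
\end{equation}

\emph{Ordered $\bx$.} Suppose that $x_1\ge\dots\ge x_6$. For $j=1,2,3$ put $N_j=K^{1-x_j}$ and $N_j'=K^{1+x_{j+3}}$. Then $N_iN_j'\le K^2$ for all $i,j$. Move the contours to $\Re\bz=(2,2,2,-2,-2,-2)$ and expand the $L$-series:
\[
\widehat\cM(\bx)=\sum_k\int W\Big(\frac kK,\frac tK\Big)\sum_f\omega_f\sum_{\bn,\bn'}\frac{\prod_j\lambda_f(n_j)\lambda_f(n_j')}{\sqrt{\ell\ell'}}\Big(\frac{\ell'}\ell\Big)^{it}\mathcal V\Big(\frac{K\bn}{Q\bN},\frac{K\bn'}{Q\bN'}\Big)dt.
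\]
The function $G$ is divisible by the Vandermonde determinants of $(z_1,z_2,z_3)$ and of $(z_4,z_5,z_6)$. So $\mathcal V$ is obtained from a fixed $\mathcal V_0\in C_c^\infty((0,\infty)^6)$ by applying $\mathcal D$ in each triple of variables. The sum is empty unless all $N_j,N_j'\gg1$.

Apply \eqref{hecke} and the Petersson formula \cite[Proposition 14.5]{IK},
\[
\sum_{f\in H_{2k}}\omega_f\lambda_f(n)\lambda_f(n')=\delta_{n,n'}+2\pi(-1)^k\sum_{c\ge1}\frac{S(n,n';c)}cJ_{2k-1}\Big(\frac{4\pi\sqrt{nn'}}c\Big).
\]
The integral over $t$ makes the Kloosterman terms negligible unless $N_1N_2N_3\asymp N_1'N_2'N_3'$. In that case we change $N_1'$ by a bounded factor to make the products equal. Separate $\bn$, $\bn'$ and $Q/K$ in $\mathcal V_0$. The Kloosterman terms become $K^2$ times a sum of $\ll Y^{O(1)}$ expressions \eqref{Odef}, with $Y$ an arbitrarily small power of $K$. By Lemma \ref{final} they are $O(K^{2-\delta_1/2})$.

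In the diagonal terms $\ell=m^2n$ and $\ell'=m'^2n$. The integral over $t$ forces $|m-m'|\le mK^{\varepsilon-1}$, so the terms with $m\ne m'$ contribute $O(K^{1+\varepsilon})$. For the terms with $m=m'$, put
\[
A_\alpha(m,n)=\sum_{\ell=m^2n}\kappa(m;\bn)\prod_jn_j^{-\alpha_j}.
\]
By \eqref{hecke} and Cauchy's identity for Schur polynomials, $A_\alpha$ is multiplicative and $A_\alpha(p^a,p^b)=s_{(a+b,a,0)}(p^{-\alpha_1},p^{-\alpha_2},p^{-\alpha_3})$. A second application of that identity gives
\[
\sum_{m,n}\frac{A_\alpha(m,n)A_\beta(m,n)}{m^2n}=\frac{\prod_{i,j}\zeta(1+\alpha_i+\beta_j)}{\zeta(3+\sum\alpha_i+\sum\beta_j)}.
\]
Take $\alpha=(z_1,z_2,z_3)$ and $\beta=-(z_4,z_5,z_6)$. We see that the terms with $m=m'$ give exactly $\widehat\cP_{\{1,2,3\}}(\bx)$.

For any other $I$ there are $i\in I$ and $j\notin I$ with $j<i$, and hence $x_j\ge x_i$. Moving to $\Re z_i=-1/2$ and $\Re z_j=1/2$ gives
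\[
\widehat\cP_I(\bx)\ll K^{1+(x_i-x_j)/2}\le K.
\]
This proves \eqref{core} for ordered $\bx$.

If $G$ is multiplied by a fixed polynomial, the treatment of the Kloosterman terms is unchanged. Estimating the diagonal trivially, we then get $\widehat\cM(\bx)\ll K^{2+\varepsilon}$ for ordered $\bx$.

\emph{General $\bx$.} The functional equation is
\[
L_f(\tfrac12+s)=(-1)^kX_k(s)L_f(\tfrac12-s),\qquad X_k(s)=(2\pi)^{2s}\frac{\Gamma(k-s)}{\Gamma(k+s)}.
\]
For imaginary $z$, Stirling's formula gives
\[
\frac{X_k(it+z)}{X_k(it)}=Q^{-2z}\Big(1+\sum_{j=1}^4K^{-j}p_j\Big(z;\frac kK,\frac tK\Big)+O\Big(\frac{(1+|z|)^{O(1)}}{K^5}\Big)\Big),
\]
where the $p_j$ are polynomials in $z$ with smooth coefficients. The reciprocal has an expansion of the same kind.

Let $\tau\in S_6$. It moves equally many variables from each triple to the other, so the factors $(-1)^kX_k(it)$ cancel. Using the convexity bound for the remainder, we get, for imaginary $\bz$,
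\[
\cM(\tau\bz)=\cM(\bz)+\sum_hK^{-j_h}q_h(\bz)\cM_h(\bz)+O\big(K(1+|\bz|)^{O(1)}\big).
\]
The sum is finite, $j_h\ge1$, the $q_h$ are polynomials, and $\cM_h$ is $\cM$ with another fixed weight in place of $W$. Since $G$ is antisymmetric, for ordered $\bx$ we obtain
\[
\widehat\cM(\tau\bx)=\operatorname{sgn}(\tau)\widehat\cM(\bx)+O(K^{1+\varepsilon}).
\]
As $\sum_I\cP_I$ is symmetric, \eqref{core} follows for all $\bx$.

\emph{Inversion.} We have
\[
G(\bz)\mathcal E(\bz)=(\log K)^6\int_{\R^6}\widehat{\mathcal E}(\bx)K^{\bx\cdot\bz}d\bx .
\]
By \eqref{tail} and \eqref{core}, this is $O(K^{2-\delta})$ for $\max|z_j|\le7\delta$, if $\delta$ is small enough. On the torus $|z_j|=(j+1)\delta$ we have $|G|\gg1$, and $\mathcal E$ is holomorphic in the corresponding polydisc. Cauchy's formula completes the proof. \qed

\section{Proof of Theorem \ref{T2}}

Consider the Fr\'echet space of smooth functions $W$ supported in $[1/2,3]\times[-2,2]$. The linear forms $W\mapsto K^{\delta-2}\mathcal E(0)$, for $K\ge2$, are continuous. They are pointwise bounded by Theorem \ref{T1}. By the Banach--Steinhaus theorem there is an $A$ such that
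\[
\mathcal E(0)\ll\|W\|_{C^A}K^{2-\delta}.
\]

For $1/K\le\rho\le1/4$, choose smooth functions $0\le W_-\le W_+\le1$ which bound the indicator function of $K^{-1}(J_1\times J_2)$ from below and above. We may assume that they agree outside the $\rho$-neighbourhood of its boundary and that $\|W_\pm\|_{C^A}\ll\rho^{-A}$. At $\bz=0$ the product of $L$-series in $\cM$ is $|L_f(1/2+it)|^6\ge0$. So the moment in Theorem \ref{T2} differs from its main term by
\[
O\big(\rho K^2\log^9K+\rho^{-A}K^{2-\delta}\big).
\]
Taking $\rho=K^{-\delta/(A+1)}$, for large $K$, proves the theorem with a smaller $\delta$. \qed

\begin{thebibliography}{99}
\bibitem{BF} V.\,A. Bykovskii, D.\,A. Frolenkov, \emph{Asymptotic formulae for the second moments of $L$-series associated to holomorphic cusp forms on the critical line}, Izv. Math. 81 (2017).
\bibitem{CL} V. Chandee, X. Li, \emph{The sixth moment of automorphic $L$-functions}, Algebra Number Theory 11 (2017).
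\bibitem{CLMR} V. Chandee, X. Li, K. Matom\"aki, M. Radziwi\l\l, \emph{The eighth moment of Dirichlet $L$-functions II}, arXiv:2307.13194.
\bibitem{CFKRS} J.\,B. Conrey, D.\,W. Farmer, J.\,P. Keating, M.\,O. Rubinstein, N.\,C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem{CG} J.\,B. Conrey, A. Ghosh, \emph{A conjecture for the sixth power moment of the Riemann zeta-function}, Int. Math. Res. Not. (1998), no. 15.
\bibitem{CIS} J.\,B. Conrey, H. Iwaniec, K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. 22 (2012).
\bibitem{EMV} M. Einsiedler, G. Margulis, A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
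\bibitem{EKP} P. Etingof, D. Kazhdan, A. Polishchuk, \emph{When is the Fourier transform of an elementary function elementary?}, Selecta Math. 8 (2002).
\bibitem{HB} D.\,R. Heath-Brown, \emph{The fourth power moment of the Riemann zeta function}, Proc. London Math. Soc. 38 (1979).
\bibitem{Iv} A. Ivi\'c, \emph{On the moments of Hecke series at central points}, Funct. Approx. Comment. Math. 30 (2002).
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{KP} D. Kazhdan, A. Polishchuk, \emph{Minimal representations: spherical vectors and automorphic functionals}, in Algebraic Groups and Arithmetic, Tata Inst. Fund. Res., 2004.
\bibitem{Kh} R. Khan, \emph{The fifth moment of Hecke $L$-functions in the weight aspect}, Math. Proc. Cambridge Philos. Soc. 168 (2020).
\bibitem{LMWY} E. Lindenstrauss, A. Mohammadi, Z. Wang, L. Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, arXiv:2503.21064.
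\bibitem{Luo} W. Luo, \emph{The spectral mean value for linear forms in twisted coefficients of cusp forms}, Acta Arith. 70 (1995).
\bibitem{NV} P.\,D. Nelson, A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem{Y} M.\,P. Young, \emph{The second moment of $GL(3)\times GL(2)$ $L$-functions, integrated}, Adv. Math. 226 (2011).
\end{thebibliography}
\end{document}
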